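\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Trofimov's theorem below $\exp(n^{2/3})$]{Trofimov's theorem for transitive graphs\\ of growth exponent less than $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected, locally finite, transitive graph whose balls of radius $n$ have at most $\exp(Cn^\alpha)$ vertices, where $\alpha<2/3$. We prove that $\Aut(G)$ has a compact open normal subgroup, so that $G$ is quasi-isometric to a Cayley graph. Trofimov proved this for polynomial growth, and Cornulier showed that subexponential growth is not enough. It follows that Grigorchuk's Gap Conjecture holds for transitive graphs if and only if it holds for finitely generated groups. Under the same growth bound, compactly generated locally compact groups are compact-by-Lie, and commensurated subgroups of finitely generated groups are commensurable with normal subgroups.
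\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be a connected, locally finite graph with a root $o$, and let $B(x,n)$ be the ball of radius $n$ around $x$. The graph is \textbf{transitive} if $\Aut(G)$ acts transitively on $V$. With the topology of pointwise convergence, $\Aut(G)$ is a totally disconnected, locally compact (t.d.l.c.) group whose vertex stabilizers are compact and open. Such a group is \textbf{compact-by-discrete} if it has a compact open normal subgroup $M$. If this holds for a closed transitive subgroup $\Gamma\le\Aut(G)$, then the orbits of $M$ are finite, and the finitely generated group $\Gamma/M$ permutes them with finite stabilizers. Large-scale questions about $G$ then become questions about a Cayley graph.

Trofimov \cite{Tro} proved that this is the case for every transitive graph of polynomial growth. His theorem is the reason why Gromov's theorem applies to transitive graphs. He also made a conjecture which would imply the same conclusion for all graphs of subexponential growth, but Cornulier \cite{Cor} disproved it. This left open how slowly a counterexample can grow, and whether any stretched exponential bound is enough. The scale $\exp(\sqrt n)$ is of special interest. Grigorchuk's \textbf{Gap Conjecture} \cite{Gri} asserts that a finitely generated group growing strictly more slowly than $\exp(\sqrt n)$ has polynomial growth. Even if it is true, its analogue for transitive graphs could conceivably fail because of a non-discrete automorphism group.

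We show that Trofimov's conclusion holds up to this scale and well beyond it. Our hypothesis is that
\begin{equation}\label{eq:growth}
|B(o,n)|\le \exp(Cn^\alpha)\quad\text{for all } n\ge1,\qquad\text{where } C<\infty \text{ and } 0<\alpha<2/3 .
\end{equation}

\begin{theorem}[Transitive graphs]\label{thm:main}
Let $G$ be a connected, locally finite, transitive graph satisfying \eqref{eq:growth}. Then every closed transitive subgroup of $\Aut(G)$ is compact-by-discrete. In particular, $G$ is quasi-isometric to a Cayley graph.
\end{theorem}

The exponent has a simple heuristic explanation. In the standard examples with infinite stabilizers, such as lamplighter graphs, the stabilizer of $o$ acts by switching lamps. A random walk meets at least of order $\sqrt t$ lamps by time $t$, so its entropy is at least of that order. A walk with entropy of order $\sqrt t$ travels a distance of order at most $t^{3/4}$. A ball of radius $n=t^{3/4}$ should therefore contain $\exp(cn^{2/3})$ vertices.

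A general group comes with no lamps. Our substitute is Proposition~\ref{prop:key}, a diffusive lower bound valid in suitable lattices of subgroups. It forces a counterexample to Theorem~\ref{thm:main} to contain a noncompact, topologically perfect normal subgroup that is a union of compact prosolvable groups. We then show that this subgroup produces almost exponential growth. Theorem~\ref{thm:main} and the following consequences are proved in Section~\ref{sec:prosolvable}.

\begin{corollary}[Gap Conjecture]\label{cor:gap}
The Gap Conjecture holds for all connected, locally finite, transitive graphs if and only if it holds for all finitely generated groups.
\end{corollary}

\begin{corollary}[Locally compact groups]\label{cor:lie}
Let $L$ be a locally compact group generated by a compact symmetric neighborhood $\Sigma$ of the identity. Suppose that $\Sigma^n$ has Haar measure at most $\exp(Cn^\alpha)$ for all $n\ge1$, where $\alpha<2/3$. Then $L$ has a compact normal subgroup $M$ such that $L/M$ is a Lie group.
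\end{corollary}

Two subgroups are \textbf{commensurable} if their intersection has finite index in both. A subgroup is \textbf{commensurated} if it is commensurable with each of its conjugates.

\begin{corollary}[Commensurated subgroups]\label{cor:comm}
If a Cayley graph of a finitely generated group satisfies \eqref{eq:growth}, then every commensurated subgroup of that group is commensurable with a normal subgroup.
\end{corollary}

\subsection*{Related works}
Losert \cite{Los} proved Corollary~\ref{cor:lie} for polynomial growth, and Woess \cite{Woe} used this to reprove Trofimov's theorem. A polynomial bound along a sequence of radii is also enough; see \cite{Los4}. The closest earlier result is the finitary theorem of Tessera and Tointon \cite{TT}. It assumes $|B(o,3n)|\le K|B(o,n)|$ at a single scale $n\ge n_0(K)$, with $n_0$ ineffective, and it also produces a virtually nilpotent quotient. To our knowledge, the conclusion of Theorem~\ref{thm:main} does not appear in the literature for any $\alpha>0$. In the other direction, Cornulier's example is built from the groups of Bartholdi and Erschler \cite{BE}. Eskin, Fisher and Whyte \cite{EFW} showed that certain transitive graphs of exponential growth are not quasi-isometric to any Cayley graph. For progress on the Gap Conjecture for discrete groups, which we do not address, see \cite{Gri,ST,EMST}.

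Several of our tools have classical origins. Finding an invariant subgroup as an extremal element of a lattice goes back to Schlichting \cite{Sch}, Bergman and Lenstra \cite{BL}, and Chermak and Delgado \cite{CD}. Proposition~\ref{prop:key} runs such an argument along a random walk. The entropy estimates of Section~\ref{sec:entropy} are standard \cite{KV,Ers,BDKY}. Minimizing the degree of a quotient graph, and intersecting chains of normal subgroups, are techniques from \cite{CM,RW}. Section~\ref{sec:reduction} uses Wielandt's theory of subnormal subgroups \cite{Wie}. Counting subproducts along a chain of subgroups, as we do in Section~\ref{sec:prosolvable}, is an idea of Milnor \cite{Mil}.

\subsection*{Organization}
Section~\ref{sec:prelim} collects facts about normal subgroups and entropy. Section~\ref{sec:key} proves the diffusive lower bound and applies it in three settings. Section~\ref{sec:reduction} reduces Theorem~\ref{thm:main} to the case of prosolvable stabilizers, which is treated in Section~\ref{sec:prosolvable}. Section~\ref{sec:conclusion} lists some questions.

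\medskip
\noindent{\bf Notations.}
We write $\Gamma_x$ for the stabilizer of a vertex $x$, and $d$ for the degree of the graph. The $k$-th derived subgroup of a group $L$ is $L^{(k)}$. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ that may depend on the groups and the graph, but not on times, radii or vertices.

\section{Preliminaries}\label{sec:prelim}

Let $\Gamma$ be a compactly generated t.d.l.c.\ group. For every compact open subgroup $K$, there is a connected, locally finite, $\Gamma$-invariant graph $G$ on $\Gamma/K$, with root $o=K$. It is called a \textbf{Cayley--Abels graph}, and any two such graphs are quasi-isometric \cite{KM}. The set $S=\{g: go\in B(o,1)\}$ is compact and symmetric, and $S^n=\{g:go\in B(o,n)\}$ for $n\ge1$. If the action is faithful, then $\Gamma$ is a closed subgroup of $\Aut(G)$.

Fix $\alpha\in(0,2/3)$, and call $\Gamma$ \textbf{slow} if its Cayley--Abels graphs satisfy \eqref{eq:growth}. For a closed normal subgroup $N$, the graph $G/N$ of $N$-orbits is a Cayley--Abels graph of $\Gamma/N$. Hence quotients of slow groups are slow. Unless another group is named, ``normal'' and ``conjugate'' refer to $\Gamma$.

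\subsection{Normal subgroups}

A closed normal subgroup $N$ is called
\begin{itemize}
\item \textbf{semiregular} if $N\cap\Gamma_o=\{1\}$, in which case $N$ is discrete;
\item \textbf{locally elliptic} if each compact subset of $N$ lies in a compact subgroup;
\item \textbf{normally compactly generated} if it is generated by the conjugates of a compact set.
\end{itemize}
We say that the action of $\Gamma$ on $G$ is \textbf{reduced} if every compact normal subgroup is semiregular. A reduced action is faithful. It remains reduced if we pass to a Cayley--Abels graph whose root stabilizer is an open subgroup of $\Gamma_o$.

\begin{lemma}\label{lem:normal}
Suppose that $\Gamma$ acts faithfully on $G$.
\begin{itemize}
\item[(i)] If a closed normal subgroup $N$ is not semiregular, then some element of $N\cap\Gamma_o$ moves a neighbor of $o$.
\item[(ii)] Every non-semiregular closed normal subgroup contains a minimal one.
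\item[(iii)] There is a compact normal subgroup $M$ such that the action of $\Gamma/M$ on $G/M$ is reduced.
\end{itemize}
\end{lemma}

\begin{proof}
A nontrivial element of $N\cap\Gamma_o$ fixes some vertex and moves one of its neighbors. Conjugating gives (i). The elements of $\Gamma_o$ that move a neighbor of $o$ form a compact set. By (i), the intersection of a chain of non-semiregular closed normal subgroups meets this set, so Zorn's lemma gives (ii).

For (iii), choose a compact normal subgroup $M$ that minimizes the degree of $G/M$. Enlarge $M$ to the kernel of the action on $G/M$, which is still compact. By (i), a non-semiregular compact normal subgroup of $\Gamma/M$ would identify two neighbors of the root and lower the degree further.
\end{proof}

\begin{lemma}\label{lem:cocompact}
Let $N$ be a closed normal subgroup that is locally elliptic and normally compactly generated. Then $N$ is generated by the conjugates of a compact open subgroup $A\le N$ normalized by $\Gamma_o$. Moreover, every discrete normal subgroup $D\le N$ with $N/D$ compact is normally compactly generated.
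\end{lemma}

\begin{proof}
Take a compact set whose conjugates generate $N$. Its $\Gamma_o$-conjugates and $N\cap\Gamma_o$ generate the required subgroup $A$. Let $N_j$ be generated by the groups $gAg^{-1}$ with $g\in S^j$. These compact open subgroups exhaust $N$, so $N=N_jD$ for some $j$. Let $D_0$ be generated by the conjugates of the finite group $N_{j+1}\cap D$. For $s\in S$ we have
\[
sN_js^{-1}\le N_{j+1}=N_j(N_{j+1}\cap D)\le N_jD_0 .
\]
Thus $N_jD_0$ is normal, and so it equals $N$. It follows that $D=(N_j\cap D)D_0=D_0$.
\end{proof}

\subsection{Entropy of the random walk}\label{sec:entropy}

Let $(X_t)_{t\ge0}$ be the walk that steps from $x$ to a uniform vertex of $B(x,1)$. We write $p_t(x,y)$ for its transition probabilities and $\E_x$ for expectation when $X_0=x$. The default starting point is $o$. Let $H_t$ be the Shannon entropy of $X_t$, and put
\[
\beta:=\frac{\alpha}{2-\alpha}<\frac12 .
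\]

\begin{lemma}\label{lem:entropy}
If $\Gamma$ is slow, then for all $t\ge1$ and $x\in V$,
\begin{gather}
\E\log|\Gamma_oX_t|\le H_t\lesssim t^\beta,\label{eq:entropy}\\
\|p_t(x,\cdot)-p_t(o,\cdot)\|_1\lesssim \dist(o,x)\,t^{-1/4}.\label{eq:tv}
\end{gather}
\end{lemma}

\begin{proof}
The function $p_t(o,\cdot)$ is constant on $\Gamma_o$-orbits, so $p_t(o,x)\le1/|\Gamma_ox|$. This gives the first inequality. The Varopoulos--Carne bound $p_t(o,x)\le2\exp(-\dist(o,x)^2/2t)$, for which see \cite[Chapter 13]{LP}, gives $\E\dist(o,X_t)^2\le2t(H_t+\log2)$. Conditioning on $\dist(o,X_t)$ and applying \eqref{eq:growth} and Jensen's inequality, we get
\[
H_t\le\log(t+1)+C\big(2t(H_t+\log2)\big)^{\alpha/2},
\]
which yields \eqref{eq:entropy}.

By transitivity, $H_{t+1}-H_t$ is the mutual information of $X_1$ and $X_{t+1}$. It is nonincreasing in $t$, hence at most $H_t/t\lesssim t^{-1/2}$. Pinsker's inequality now gives $\|p_t(y,\cdot)-p_{t+1}(o,\cdot)\|_1\lesssim t^{-1/4}$ for all $y\in B(o,1)$. The triangle inequality gives \eqref{eq:tv}.
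\end{proof}

\section{A diffusive lower bound for subgroups}\label{sec:key}

Throughout this section $\Gamma$ is slow. Let $\Gamma$ act by automorphisms on an abstract group $\Lambda$, and let $(A_x)_{x\in V}$ be subgroups of $\Lambda$ such that
\begin{equation}\label{eq:family}
A_{gx}=g\cdot A_x,\qquad \log[A_x:A_x\cap A_y]\lesssim\log|\Gamma_xy| .
\end{equation}
For a subgroup $W$ commensurable with $A_o$, define its \textbf{size} by
\[
m(W):=\log[W:W\cap A_o]-\log[A_o:W\cap A_o].
\]
Then $m(W)-m(W')=\log[W:W']$ whenever $W'\le W$.

The size is $\Gamma$-invariant. Indeed, $\chi(g):=m(g\cdot W)-m(W)$ does not depend on $W$, so $\chi$ is a homomorphism. Taking $W=A_o$ gives $|\chi(g)|\lesssim\dist(o,go)^\alpha$, and applying this to the powers of $g$ gives $\chi(g)=0$. In the special case $A_x=\Gamma_x$, this says that
\begin{equation}\label{eq:unimod}
|\Gamma_xy|=|\Gamma_yx|\qquad\text{for all }x,y\in V .
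\end{equation}

\subsection{The general estimate}

Suppose that for each vertex $x$ we have a family $\cL_x$ of subgroups commensurable with $A_o$, such that:
\begin{itemize}
\item $\cL_{gx}=g\cdot\cL_x$ for all $g\in\Gamma$;
\item if $W,W'\in\cL_x$, then $W\cap W'$ and the product set $WW'$ belong to $\cL_x$;
\item some member $W_0$ of $\cL_o$ is contained in $A_o$.
\end{itemize}
We attach a random subgroup $U_t$ to the walk in one of two ways. In the \textbf{endpoint version}, $U_t=A_{X_t}$. In the \textbf{range version}, $\Lambda$ is abelian and $U_t=A_{X_0}A_{X_1}\cdots A_{X_t}$. For $\theta\in(0,1)$, define
\[
J_{x,t}(\theta,W):=\E_x\log[W:W\cap U_t]-\theta\,m(W),\qquad
\Phi_t(\theta):=\inf_{W\in\cL_x}J_{x,t}(\theta,W).
\]
By invariance, $\Phi_t$ does not depend on $x$. We can also write
\begin{equation}\label{eq:rewrite}
J_{x,t}(\theta,W)=\E_x\Big[(1-\theta)\log[W:W\cap U_t]+\theta\log[U_t:W\cap U_t]-\theta\,m(U_t)\Big].
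\end{equation}
Since $U_t$ takes finitely many values, an upper bound on $J_{x,t}(\theta,W)$ bounds all the indices in \eqref{eq:rewrite}. Hence the infimum is attained, and on each compact subinterval of $(0,1)$ the function $\Phi_t$ is a minimum of finitely many affine functions.

For $W,W'\in\cL_x$ we have $m(WW')+m(W\cap W')=m(W)+m(W')$. Also, $WW'\cap U_t$ contains $(W\cap U_t)(W'\cap U_t)$, so $[WW'\cap U_t:W'\cap U_t]\ge[W\cap U_t:W\cap W'\cap U_t]$. Therefore
\begin{equation}\label{eq:submod}
J_{x,t}(\theta,WW')+J_{x,t}(\theta,W\cap W')\le J_{x,t}(\theta,W)+J_{x,t}(\theta,W').
\end{equation}
In particular, a product of minimizers is a minimizer. The minimizers have only finitely many sizes, so there is a largest one, which we denote by $W_{x,t}(\theta)$. It satisfies $W_{gx,t}(\theta)=g\cdot W_{x,t}(\theta)$.

\begin{proposition}\label{prop:key}
Let $T\ge1$ be an integer and let $0<\theta_0\le1/2$. Suppose that for all $t\in[T,2T]$ and $\theta\in[\theta_0/2,\theta_0]$,
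\begin{itemize}
\item[(a)] $W_{o,t}(\theta)$ belongs to $\cL_y$ for every neighbor $y$ of $o$;
\item[(b)] $W_{o,t}(\theta)$ is not $\Gamma$-invariant.
\end{itemize}
Then, for a constant $c>0$ independent of $T$ and $\theta_0$,
\[
\rho_T:=1+\max_{t\le2T}\E\big[m(U_t)+\log[A_o:A_o\cap U_t]\big]\ \ge\ c\,\theta_0\sqrt T .
\]
\end{proposition}

\begin{proof}
Write $I=[\theta_0/2,\theta_0]$, and note that $m(U_t)\ge0$.

\medskip
\noindent\textit{Step 1: counting the affine pieces.}
By \eqref{eq:rewrite}, and by testing with $W_0$, we have $|\Phi_t|\lesssim\rho_T$ on $(0,1)$ for $t\le2T$. Since $\Phi_t$ is concave, its slopes on $I$ are $O(\rho_T/\theta_0)$. At a breakpoint $\theta$, the right slope is $-m(W_{o,t}(\theta))$. The left slope is $-m(W)$ for another minimizer $W$, which is a proper subgroup of $W_{o,t}(\theta)$. The slope thus drops by at least $\log2$, and $\Phi_t$ has $k\lesssim\rho_T/\theta_0$ affine pieces in $I$.

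Let $\delta_t(\theta)$ be the distance from $\theta$ to the nearest endpoint of one of these pieces. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:delta}
\frac1{|I|}\int_I\delta_t(\theta)\,d\theta\ge\frac{|I|}{4k}\gtrsim\frac{\theta_0^2}{\rho_T}.
\end{equation}

\noindent\textit{Step 2: stability of the minimizer.}
Fix $\theta\in I$ with $\delta=\delta_t(\theta)>0$, and put $W_*=W_{y,t}(\theta)$. We claim that
\begin{equation}\label{eq:gap}
J_{y,t}(\theta,W)\ge\Phi_t(\theta)+\delta\log2\qquad\text{for all }W\in\cL_y\setminus\{W_*\}.
\end{equation}
The subgroup $W_*$ is a minimizer on all of $[\theta-\delta,\theta+\delta]$. If $W$ contains $W_*$ or is contained in it, then $J_{y,t}(\cdot,W)-J_{y,t}(\cdot,W_*)$ is a nonnegative affine function on this interval, with slope at least $\log2$ in absolute value. This gives \eqref{eq:gap} for such $W$. In general, at least one of $WW_*$ and $W\cap W_*$ differs from $W_*$, so the claim follows from \eqref{eq:submod}.

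\medskip
\noindent\textit{Step 3: one step of the walk.}
Let $T\le t<2T$, $\theta\in I$ and $W=W_{o,t+1}(\theta)$. Let $U'$ be the subgroup attached to the path $(X_1,\dots,X_{t+1})$. In both versions $U'\le U_{t+1}$, so $[W:W\cap U']\le[W:W\cap U_{t+1}]\,[U_{t+1}:U']$. Taking logarithms and expectations, we get
\begin{equation}\label{eq:step}
\frac1{d+1}\sum_{y\in B(o,1)}J_{y,t}(\theta,W)\le\Phi_{t+1}(\theta)+\E m(U_{t+1})-\E m(U_t).
\end{equation}
By (a), each summand is at least $\Phi_t(\theta)$. The subgroups $W_{y,t}(\theta)$ with $y\in B(o,1)$ are not all equal, since otherwise $S$ would fix $W_{o,t}(\theta)$, contrary to (b). So $W$ differs from one of them, and \eqref{eq:gap} and \eqref{eq:step} give
\[
\frac{\log2}{d+1}\,\delta_t(\theta)\le\Phi_{t+1}(\theta)-\Phi_t(\theta)+\E m(U_{t+1})-\E m(U_t).
\]
Sum over $t$ and average over $\theta\in I$. By \eqref{eq:delta}, we obtain $T\theta_0^2/\rho_T\lesssim\rho_T$.
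\end{proof}

In the endpoint version we have $m(U_t)=0$, so \eqref{eq:entropy} and \eqref{eq:family} give
\begin{equation}\label{eq:rho}
\rho_T\lesssim T^\beta .
\end{equation}

\subsection{The abelian case}

When $\cL_x$ does not depend on $x$, condition (a) is automatic. This has two consequences.

\begin{lemma}\label{lem:sets}
Let $\Gamma$ act on a set $Y$, and let $\cA_x\subset Y$ satisfy $\cA_{gx}=g\cA_x$ and $|\cA_x\setminus\cA_y|\lesssim\log|\Gamma_xy|$. Then $\cA_o$ differs by a finite set from a $\Gamma$-invariant subset of $Y$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the $\mathbb F_2$-vector space with basis $Y$, and let $A_x$ be the span of $\cA_x$. Let $\cL_x$ consist of the spans of the sets that differ from $\cA_o$ by a finite set. If none of these is invariant, the endpoint version of Proposition~\ref{prop:key} with $\theta_0=1/2$ contradicts \eqref{eq:rho}.
\end{proof}

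\begin{lemma}\label{lem:abelian}
Let $N$ be a closed abelian normal subgroup of a slow group $\Gamma$. If $N$ is locally elliptic and normally compactly generated, then it is compact.
\end{lemma}

\begin{proof}
Take $A$ from Lemma~\ref{lem:cocompact}, and pass to a Cayley--Abels graph with root stabilizer $\Gamma_oA$. The groups $A_x:=N\cap\Gamma_x$ now generate $N$. Let $\cL_x$ consist of all compact open subgroups of $N$, and use the range version. Since $A_o\le U_t$, replacing $W$ by $WA_o$ does not change $[W:W\cap U_t]=[WU_t:U_t]$. Hence $W_{o,t}(\theta)$ contains $A_o$. If $N$ is not compact, then (b) holds, and $\rho_T\gtrsim\sqrt T$. To contradict \eqref{eq:entropy}, it suffices to show that $\E m(U_t)\le H_t$.

Let $g_1,g_2,\dots$ be independent samples from left Haar measure on $S$, normalized to have mass one. Put $h_0=1$ and $h_k=g_1\cdots g_k$, and realize the walk as $X_k=h_ko$. Let $a_0,a_1,\dots$ be further independent samples from the Haar measure of $A_o$. The vertex
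\[
(a_0g_1)(a_1g_2)\cdots(a_{t-1}g_t)\,o=\Big(\prod_{k=0}^{t-1}h_ka_kh_k^{-1}\Big)X_t
\]
has the same law as $X_t$. Given $g_1,\dots,g_t$, the product on the right has the Haar distribution on $A_{X_0}\cdots A_{X_{t-1}}$. So the vertex is conditionally uniform on the orbit $U_tX_t$, which has $[U_t:A_{X_t}]=e^{m(U_t)}$ elements. Conditioning does not increase entropy, so $\E m(U_t)\le H_t$.
\end{proof}

\subsection{The general case}

In a nonabelian group, condition (a) can fail. We show that when it does, some nontrivial automorphism is imitated near $o$ by the stabilizer of $X_t$. Fix a number $\eta$ with
\[
0<\eta<\min\{1/4,\ 1/2-\beta\}.
\]

\begin{definition}\label{def:absorbed}
Let $N$ be a closed normal subgroup and let $\cT$ be an infinite set of times. We write $N^\cT$ for the set of $\gamma\in N$ such that, for every finite $F\subset V$,
\[
\sup_{t\in\cT}\ t^{\eta}\,\PP\big(\text{no element of $N\cap\Gamma_{X_t}$ agrees with $\gamma$ on $F$}\big)<\infty .
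\]
\end{definition}

\begin{proposition}\label{prop:absorb}
Suppose that the action is reduced, and let $N$ be a non-discrete closed normal subgroup. Then there is an infinite set $\cT$ such that:
\begin{itemize}
\item[(i)] $N^\cT$ is a closed normal subgroup that is not semiregular;
\item[(ii)] for all compact $\Sigma\subset N^\cT$ and finite $F\subset V$, there is a vertex $z$ such that each element of $\Sigma$ agrees on $F$ with an element of $\Gamma_z$;
\item[(iii)] $N^\cT$ is locally elliptic, and if $\Gamma_o$ is prosolvable, then so is every compact subgroup of $N^\cT$.
\end{itemize}
\end{proposition}

\begin{proof}
For any $\cT$, a union bound shows that $N^\cT$ is a subgroup. It is closed because the condition for $F$ depends only on the restriction of $\gamma$ to $F$. It is normal by \eqref{eq:tv}, since $g^{-1}X_t$ has law $p_t(g^{-1}o,\cdot)$ and $\eta<1/4$. A compact set has finitely many restrictions to $F$, so (ii) also follows from a union bound.

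Next we choose $\cT$. Let $A_x=N\cap\Gamma_x$, and let $C_x$ be the pointwise stabilizer of $B(x,1)$ in $N$. Let $\cL_x$ consist of the open subgroups of $C_x$ that are normal in $C_x$. Use the endpoint version with $\theta_0=T^{-\eta}$. The members of $\cL_o$ are infinite compact subgroups of $\Gamma_o$, so (b) holds because the action is reduced. By \eqref{eq:rho} and the choice of $\eta$, condition (a) must fail for every large $T$. Let $t\in[T,2T]$, $\theta\le T^{-\eta}$ and $W=W_{o,t}(\theta)$ witness this failure.

The group $W$ is normalized by $\Gamma_o$. If it fixed $B(o,2)$ pointwise, we would have $W\le C_y\le\Gamma_o$, and hence $W\in\cL_y$, for each neighbor $y$ of $o$. So $W$ contains an element $\gamma_T$ that moves a vertex of $B(o,2)$. Pass to a subsequence along which the times $t$ strictly increase and $\gamma_T$ converges to some $\gamma\in A_o\setminus\{1\}$. Let $\cT$ be the set of these times.

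Fix $\ell\ge1$, and let $W'\in\cL_o$ be the pointwise stabilizer of $B(o,\ell)$ in $W$. The inequality $J_{o,t}(\theta,W)\le J_{o,t}(\theta,W')$ gives
\[
\E\log\big[W:(W\cap U_t)W'\big]\le\theta\log[W:W']\le T^{-\eta}\log\big(|B(o,\ell)|!\big).
\]
The index on the left is an integer. Hence $W=(W\cap U_t)W'$ outside an event of probability $O_\ell(t^{-\eta})$. When this equality holds, some element of $U_t$ agrees with $\gamma_T$ on $B(o,\ell)$. It follows that $\gamma\in N^\cT$, which proves (i).

For (iii), let $\Sigma\subset N^\cT$ be compact. We may assume that it is symmetric and invariant under conjugation by $\Gamma_o$. By (ii), there is a vertex $z$ with $\Sigma o\subset\Gamma_zo$. If $go\in\Gamma_zo$, write $g=uk$ with $u\in\Gamma_z$ and $k\in\Gamma_o$. Then $g\Sigma o=u\Sigma o\subset\Gamma_zo$. By induction, $\langle\Sigma\rangle o$ lies in the finite set $\Gamma_zo$, so $\langle\Sigma\rangle$ has compact closure. Finally, let $L\le N^\cT$ be compact and let $F$ be a finite $L$-invariant set. By (ii), the group induced by $L$ on $F$ is contained in the group induced by the setwise stabilizer of $F$ in some $\Gamma_z$. This group is solvable if $\Gamma_o$ is prosolvable.
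\end{proof}

\section{Reduction to the prosolvable case}\label{sec:reduction}

In this section we remove the nonabelian composition factors from the stabilizer.

\begin{proposition}\label{prop:prosolvable}
If $\Gamma$ is slow and its action is reduced, then $\Gamma_o$ has an open prosolvable subgroup.
\end{proposition}

The plan is to represent these factors by subgroups and to apply Lemma~\ref{lem:sets}. An \textbf{atom} of a finite group $L$ is a subnormal subgroup that is perfect and has a unique maximal normal subgroup. We use three classical facts. The first two are due to Wielandt \cite{Wie} (see also \cite{LS}), and the third to Babai, Cameron and P\'alfy \cite{BCP}.
\begin{itemize}
\item[(F1)] Let $L=L_0>L_1>\cdots$ be a composition series. Each nonabelian factor $L_i/L_{i+1}$ corresponds to exactly one atom contained in $L_i$ but not in $L_{i+1}$, and all atoms arise in this way.
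\item[(F2)] A perfect subnormal subgroup $P$ of $L$ satisfies $PQ=QP$ for every subnormal subgroup $Q$ of $L$.
\item[(F3)] A primitive permutation group of degree $q$ whose composition factors have order at most $b$ has order at most $q^{c(b)}$.
\end{itemize}
Applying (F1) to a series through a normal subgroup $C$ of $L$, we see that the atoms of $L$ not contained in $C$ map bijectively onto the atoms of $L/C$.

For a profinite group $K$, let $\cA(K)$ be the set of nontrivial closed subgroups whose image in each finite continuous quotient of $K$ is trivial or an atom. Let $C$ be an open normal subgroup of $K$. By taking inverse limits, the members of $\cA(K)$ not contained in $C$ correspond bijectively to the atoms of $K/C$. The members contained in $C$ are exactly those of $\cA(C)$, as one sees in the quotients $K/C'$ with $C'\le C$. In particular, $K$ is prosolvable if and only if $\cA(K)$ is empty. We write $\cA_x=\cA(\Gamma_x)$.

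\begin{lemma}\label{lem:atoms}
We have $|\cA_x\,\triangle\,\cA_y|\lesssim\log|\Gamma_xy|$ for all $x,y\in V$.
\end{lemma}

\begin{proof}
The pointwise stabilizers of the balls around $x$ form a series in $\Gamma_x$ whose factors embed in powers of $\operatorname{Sym}(d)$. So the composition factors of all finite continuous quotients of open subgroups of $\Gamma_x$ have order at most $d!$.

Let $K'<K$ be open subgroups of $\Gamma_x$ with $K'$ maximal in $K$, and let $C$ be the kernel of the action of $K$ on $K/K'$. By (F3), $\log|K/C|\lesssim\log[K:K']$. The sets $\cA(K)$ and $\cA(K')$ both contain $\cA(C)$, and each has at most $\log_2|K/C|$ other members. Hence $|\cA(K)\,\triangle\,\cA(K')|\lesssim\log[K:K']$. Sum this bound along maximal chains from $\Gamma_x$ and from $\Gamma_y$ down to $\Gamma_x\cap\Gamma_y$, and use \eqref{eq:unimod}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:prosolvable}]
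Let $\Gamma$ act by conjugation on $Y=\bigcup_x\cA_x$. By Lemmas~\ref{lem:sets} and~\ref{lem:atoms}, some invariant set $\cA\subset Y$ differs from $\cA_o$ by a finite set. After deleting finitely many finite orbits from $\cA$, we may assume that every member of the finite set $Z=\cA\setminus\cA_o$ has an infinite orbit.

By Neumann's separation lemma \cite{Neu}, finitely many points with infinite orbits can be moved simultaneously off any finite set. Points with finite orbits never enter $Z$. So any two members $P,Q$ of $\cA$ can be conjugated simultaneously into $\cA_o$. Applying (F2) in the finite quotients of $\Gamma_o$, we get $PQ=QP$.

Let $M_0\le\Gamma_o$ be the closed subgroup generated by the members of $\cA\cap\cA_o$. Then $M_0$ and the members of $Z$ are compact subgroups that permute pairwise, so their product is a compact subgroup. It is the closed subgroup generated by the members of $\cA$, and hence it is normal. Since the action is reduced, $M_0$ is trivial. Thus $\cA\cap\cA_o$ is empty, and $\cA_o$ is finite. Choose an open normal subgroup $C$ of $\Gamma_o$ that contains no member of $\cA_o$. Then $\cA(C)$ is empty, so $C$ is prosolvable.
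\end{proof}

\section{Growth for the prosolvable case}\label{sec:prosolvable}

We now consider the following situation, and show that it cannot occur:
\begin{equation}\label{eq:standing}
\Gamma\text{ is slow and non-discrete, its action is reduced, and }\Gamma_o\text{ is prosolvable.}
\end{equation}
Let $\Omega=\Gamma^\cT$ be the subgroup given by Proposition~\ref{prop:absorb} for $N=\Gamma$. It is locally elliptic, and its compact subgroups are prosolvable. We first deduce the main results from the next two lemmas, which are proved in Sections~\ref{sec:discrete} and~\ref{sec:nondiscrete}.

\begin{lemma}\label{lem:discrete}
Under \eqref{eq:standing}, every discrete, normally compactly generated normal subgroup $D\le\Omega$ is finite.
\end{lemma}

\begin{lemma}\label{lem:perfect}
Under \eqref{eq:standing}, let $N\le\Omega$ be a minimal non-semiregular closed normal subgroup. If $N$ is not discrete, then $N^{(1)}$ is not dense in $N$.
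\end{lemma}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma\le\Aut(G)$ be closed and transitive. By Lemma~\ref{lem:normal}(iii), after dividing by a compact normal subgroup we may assume that the action is reduced. It then suffices to show that $\Gamma$ is discrete. Suppose that it is not. By Proposition~\ref{prop:prosolvable}, we can change the Cayley--Abels graph so that \eqref{eq:standing} holds.

By Lemma~\ref{lem:normal}(ii), $\Omega$ contains a minimal non-semiregular closed normal subgroup $N$. The conjugates of $N\cap\Gamma_o$ generate an open subgroup of $N$, which equals $N$ by minimality. So $N$ is normally compactly generated. It is not compact, because the action is reduced. By Lemma~\ref{lem:discrete}, it is not discrete.

Let $D$ be the closure of $N^{(1)}$. By Lemma~\ref{lem:perfect} we have $D\ne N$, so $D$ is semiregular and hence discrete. Lemma~\ref{lem:abelian}, applied in $\Gamma/D$, shows that $N/D$ is compact. Thus $D$ is infinite, and it is normally compactly generated by Lemma~\ref{lem:cocompact}. This contradicts Lemma~\ref{lem:discrete}.

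Finally, if $M$ is a compact open normal subgroup of the original group $\Gamma$, then $G$ and a Cayley graph of $\Gamma/M$ are both Cayley--Abels graphs of $\Gamma$. They are therefore quasi-isometric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
A transitive graph of growth at most $\exp(C\sqrt n)$ satisfies \eqref{eq:growth}. It is therefore quasi-isometric to a Cayley graph, and the two graphs have equivalent growth functions. The converse holds because Cayley graphs are transitive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lie}]
Let $L^\circ$ be the identity component. By Weil's integration formula, the growth bound passes to the t.d.l.c.\ group $L/L^\circ$, which is thus slow. It acts on a Cayley--Abels graph with compact kernel, so it has a compact open normal subgroup by Theorem~\ref{thm:main}. The preimage $L_1$ of this subgroup is open and normal in $L$, and $L_1/L^\circ$ is compact. By the solution of Hilbert's fifth problem \cite{MZ}, $L_1$ has a largest compact normal subgroup $M$, and $L_1/M$ is a Lie group. Then $M$ is normal in $L$, and $L/M$ is a Lie group because it has an open Lie subgroup.
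\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:comm}]
Let $\Delta$ be generated by a finite symmetric set $\Sigma$ containing $1$, and let $K\le\Delta$ be commensurated. Join $gK$ to $gsK$ for all $g\in\Delta$ and $s\in\Sigma$, omitting loops. We have $K\Sigma K=\Sigma_1K$ for a finite set $\Sigma_1$, so the ball of radius $n$ in this graph is $\Sigma_1^nK/K$. Hence \eqref{eq:growth} holds. By Theorem~\ref{thm:main}, the automorphism group of the graph has a compact open normal subgroup. Its preimage in $\Delta$ is normal and commensurable with $K$.
\end{proof}

\subsection{The discrete case}\label{sec:discrete}

\begin{proof}[Proof of Lemma~\ref{lem:discrete}]
Suppose that $D$ is infinite. It is locally finite, and its finite subgroups are solvable. By Lemmas~\ref{lem:abelian} and~\ref{lem:cocompact} and induction, every $D^{(k)}$ has finite index in $D$ and is normally compactly generated.

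\medskip
\noindent\textit{Step 1: the derived series stabilizes.}
Let $Z_k$ be the kernel of the action of $\Gamma$ on the finite group $D/D^{(k)}$. These are decreasing open normal subgroups. Put $Z=\bigcap_kZ_k$. By compactness, there is a $k$ such that $\Gamma_o\cap Z_k$ fixes all neighbors of the root in $G/Z$. The stabilizer of that root in $Z_k$ is $(\Gamma_o\cap Z_k)Z$. As in Lemma~\ref{lem:normal}(i), normality and connectedness imply that this stabilizer acts trivially on $G/Z$. So every orbit of every $\Gamma_z$ on $G/Z$ has at most $[\Gamma_o:\Gamma_o\cap Z_k]$ elements.

By Proposition~\ref{prop:absorb}(ii), each finite subset of $Do$ lies in an orbit of some $\Gamma_z$. Hence $Do$ has finite image in $G/Z$, that is, $D\subset\Sigma\,\Gamma_oZ$ for a finite set $\Sigma$. The group $Z$ centralizes $\bar D=D/\bigcap_jD^{(j)}$, and the compact group $\Gamma_o$ has finite orbits on the discrete group $D$. So the conjugacy classes of $\bar D$ are finite.

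Since $\bar D$ is locally finite, it has a finite normal subgroup $P$ that maps onto $D/D^{(1)}$. For each $j$, the quotient of $D/D^{(j)}$ by the image of $P$ is both perfect and solvable, hence trivial. Thus $|D/D^{(j)}|\le|P|$ for all $j$. Replacing $D$ by a term of its derived series, we may assume that $D$ is perfect.

\medskip
\noindent\textit{Step 2: exponential growth.}
Take a finite subgroup $A\le D$ as in Lemma~\ref{lem:cocompact}, and set $A_{go}=gAg^{-1}$. Since $D$ is perfect, there is an $R$ such that
\begin{equation}\label{eq:local}
A_x\le\big\langle A_y:y\in B(x,R)\big\rangle^{(1)}\qquad\text{for all }x\in V .
\end{equation}
Fix $n$, and let $L$ be the finite solvable group generated by the $A_x$ with $x\in B(o,nR)$. For such $x$, let $h(x)$ be the largest $i$ with $A_x\le L^{(i)}$. By \eqref{eq:local}, for each $x\in B(o,(n-1)R)$ there is a $y\in B(x,R)$ with $h(y)<h(x)$. We thus find vertices $x_0=o,x_1,\dots,x_n$, at consecutive distances at most $R$, along which $h$ strictly decreases.

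Choose $\gamma_k\in A_{x_k}\setminus L^{(h(x_k)+1)}$. Then $\gamma_k\notin\langle\gamma_0,\dots,\gamma_{k-1}\rangle$, so the products $\gamma_n^{\varepsilon_n}\cdots\gamma_0^{\varepsilon_0}$ with $\varepsilon_i\in\{0,1\}$ are distinct. Each $\gamma_k$ moves $x_k$ by a bounded distance. By induction, each product maps $o$ to within distance $O(n)$ of $x_n$. Since $D\cap\Gamma_o$ is finite, $G$ has exponential growth, contrary to \eqref{eq:growth}.
\end{proof}

\subsection{The non-discrete case}\label{sec:nondiscrete}

Step 2 does not carry over directly. Commutators now only approximate the elements of $N$, and infinitely many elements of $N$ send $o$ to the same vertex. Instead we build a chain of subgroups that all contain $N\cap\Gamma_o$. We use the rate in Definition~\ref{def:absorbed} to control the distances between their generators.

\begin{proof}[Proof of Lemma~\ref{lem:perfect}]
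Suppose that $N^{(1)}$ is dense. Let $A_x=N\cap\Gamma_x$, let $C_x$ be the pointwise stabilizer of $B(x,1)$ in $N$, and put $N(x,r)=\langle A_y:y\in B(x,r)\rangle$. By minimality the groups $A_x$ generate $N$, and $N$ is not compact because the action is reduced.

\medskip
\noindent\textit{Step 1: iterated commutators.}
We claim that there is an $R\ge1$ such that, for all $x\in V$ and $j\ge0$,
\begin{equation}\label{eq:derived}
N(x,jR)^{(j)}\text{ meets every coset of }C_x\text{ in }A_x .
\end{equation}
The set $A_o\setminus C_o$ is compact, and it is nonempty by Lemma~\ref{lem:normal}(i). Let $\gamma$ belong to it. By minimality, the conjugates of $\gamma$ generate a dense subgroup of $N$, whose derived subgroup is then dense as well. There are finitely many cosets of $C_o$ in $A_o$, and they are open in $N$. So for some $R$, the derived subgroup of $\langle g\gamma g^{-1}:g\in S^R\rangle$ meets all of them. By continuity, the same $R$ works in a neighborhood of $\gamma$. By compactness, one $R$ works for all $\gamma\in A_o\setminus C_o$.

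Now take $x=o$ and argue by induction, the case $j=0$ being trivial. If \eqref{eq:derived} holds for $j$, pick $\gamma\in N(o,jR)^{(j)}\cap(A_o\setminus C_o)$. Its conjugates by $S^R$ lie in $N(o,(j+1)R)^{(j)}$. This gives \eqref{eq:derived} for $j+1$.

\medskip
\noindent\textit{Step 2: the group generated along a path.}
Apply Proposition~\ref{prop:absorb} to $N$. By minimality, $N^{\cT'}=N$ for an infinite set $\cT'$. Say that a vertex $z$ \textbf{covers} $x$ if $A_x=(A_x\cap A_z)C_x$. Applying Definition~\ref{def:absorbed} to coset representatives of $C_o$ in $A_o$, and then using \eqref{eq:tv}, we get
\[
\PP(X_t\text{ does not cover }x)\lesssim t^{-\eta}+\dist(o,x)\,t^{-1/4},\qquad t\in\cT' .
\]
Fix a large $t\in\cT'$ and put $n=\lfloor t^{\eta/2}\rfloor$. Let $z_0=o,z_1,\dots,z_\ell$ be any path with $\ell\le n$. Since $nt^{-\eta}+n^2t^{-1/4}\to0$, a union bound gives a vertex $z\in B(o,t)$ that covers every $z_i$.

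If $z$ covers $x$ and $y$ is a neighbor of $x$, then $A_zA_x=A_zC_x\subset A_zA_y$. So the set $A_zA_{z_i}$ does not depend on $i$. It is thus invariant under right multiplication by every $A_{z_i}$, and it contains $Q=\langle A_{z_0},\dots,A_{z_\ell}\rangle$. Therefore $Qo\subset A_zo\subset B(z,t)$, and
\begin{equation}\label{eq:index}
\log[Q:A_o]\lesssim t .
\end{equation}

\noindent\textit{Step 3: a long chain of subgroups.}
Set $x_0=o$ and $Q_0=A_o$. Given $x_k$ and $Q_k$, let $x_{k+1}$ be a vertex closest to $x_k$ with $A_{x_{k+1}}\not\le Q_k$, and put
\[
Q_{k+1}=\langle Q_k,A_{x_{k+1}}\rangle,\qquad r_k=\dist(x_k,x_{k+1})\ge1 .
\]
Each $Q_k$ is compact, open in $N$ and prosolvable. Since $N$ is not compact, the construction never stops. We claim that for $k\ge1$,
\begin{equation}\label{eq:jumps}
r_0+\dots+r_{k-1}\le n\quad\Longrightarrow\quad r_k\lesssim\log t .
\end{equation}

Choose a maximal proper subgroup $P$ of $Q_k$ that contains $Q_{k-1}$. Then $A_{x_k}\not\le P$. On the other hand, the choice of $x_k$ gives a neighbor $y$ of $x_k$ with $A_y\le Q_{k-1}$, so $C_{x_k}\le A_y\le P$. Hence some coset of $C_{x_k}$ in $A_{x_k}$ is disjoint from $P$. The choice of $x_{k+1}$ gives $N(x_k,r_k-1)\le Q_k$. By \eqref{eq:derived}, we conclude that $Q_k^{(j)}\not\le P$ for $j=\lfloor(r_k-1)/R\rfloor$.

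So $Q_k$ induces on $Q_k/P$ a primitive solvable group of derived length greater than $j$. Such a group has the form $\mathbb F_p^e\rtimes L$ with $L\le\mathrm{GL}_e(\mathbb F_p)$, where $p^e=[Q_k:P]$. A solvable linear group of dimension $e$ has derived length $O(1+\log e)$, uniformly in the field \cite{New}. Applying \eqref{eq:index} to a path of length at most $n$ through $x_0,\dots,x_k$, we get $e\lesssim t$. This proves \eqref{eq:jumps}.

\medskip
\noindent\textit{Step 4: counting vertices.}
Let $k$ be the largest index with $r_0+\dots+r_{k-1}\le n$. Since $r_0$ does not depend on $t$, \eqref{eq:jumps} gives $k\gtrsim n/\log t\gtrsim n/\log n$. Choose $\gamma_i\in A_{x_i}\setminus Q_{i-1}$ for $1\le i\le k$, and consider the vertices
\[
\gamma_k^{\varepsilon_k}\cdots\gamma_1^{\varepsilon_1}\,o,\qquad\varepsilon\in\{0,1\}^k .
\]
They are distinct. Indeed, if two coincide and $i$ is the largest index at which their exponents differ, then $\gamma_i\in Q_{i-1}A_oQ_{i-1}=Q_{i-1}$. Since $\gamma_i$ fixes $x_i$, induction shows that all these vertices lie in $B(x_k,n)$. Thus $\log|B(o,n)|\gtrsim n/\log n$ for infinitely many $n$, contrary to \eqref{eq:growth}.
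\end{proof}

\section{Concluding remarks and questions}\label{sec:conclusion}

The restriction $\alpha<2/3$ enters only through the inequality $\beta<1/2$; the other uses of \eqref{eq:growth} need only $\alpha<1$. The order $\sqrt T$ in Proposition~\ref{prop:key} cannot be improved for general families of commensurable subgroups, as one sees from the half-lines of $\mathbb Z$ under translation. We do not know whether $2/3$ is the true threshold in Theorem~\ref{thm:main}, or whether the theorem holds at $\alpha=2/3$.

Our proof uses the growth bound at all large radii, since Section~\ref{sec:nondiscrete} applies it at a radius much smaller than those used to bound the entropy. It would be useful to have a version at a single scale, in the spirit of \cite{TT}. Such a version should also apply to finite transitive graphs.

Finally, we conjecture that $H_t\gtrsim\sqrt t$ whenever $\Aut(G)$ is not compact-by-discrete. This would imply Theorem~\ref{thm:main}, and it would be sharp for the standard Cayley graph of the lamplighter group with switch-walk-switch generators. Our argument does not prove it, because Section~\ref{sec:prosolvable} finds many vertices along specially chosen paths, which the random walk need not follow.

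\end{document}
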